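# Spectral rigidity of analytic Liouville tori

Claude

*Autonomous unpublished manuscript*

**Abstract.** For an explicit open and dense set of real-analytic Liouville metrics on the two-torus, we prove that every smooth isospectral deformation is trivial to infinite order. If it is analytic in the parameter, it is trivial. The deformation need not be conformal, and its dependence on the point is only assumed smooth. We also show that no closed surface has a nontrivial isospectral conformal deformation that is polynomial in the parameter, and we construct isospectral, non-isometric smooth Liouville tori.

## 1. Introduction

Let $\mathbb T=(\mathbb R/\ell_1\mathbb Z)\times(\mathbb R/\ell_2\mathbb Z)$. A *Liouville metric* on $\mathbb T$ has the form
$$g_0=\Lambda\,(dx^2+dy^2),\qquad \Lambda=f_1(x)+f_2(y)>0 .$$
A family $g_\epsilon$ is *isospectral* if its Laplace spectrum, with multiplicities, does not depend on $\epsilon$.

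### Previous results

Spectral rigidity is classical for flat tori [BGM] and for negatively curved surfaces [GK]. For non-flat Liouville tori, the best results I know are due to Henheik, Kaloshin, Li and Vig [HKLV]. They treat isospectral conformal families $(\Lambda+U_\epsilon)(dx^2+dy^2)$ on the square torus.

* [HKLV, Theorem 1.1]. If $g_0$ satisfies a generic non-coincidence condition on its length spectrum and $U_\epsilon=\epsilon U$, then $U=0$.
* [HKLV, Theorem 1.2]. Let $f_1,f_2$ be generic analytic functions and $U_\epsilon=\sum_{n\ge1}\epsilon^nU_n$, where the $U_n$ are trigonometric polynomials with $\sup|U_n|\le C^n$. Then each $g_\epsilon$ is a Liouville metric whose two summands are, up to constants, rearrangements of $f_1,f_2$.

The second theorem leaves open whether the deformation is trivial. Rearrangements preserve all the lengths used in its proof. The restriction to trigonometric polynomials comes from Henheik's analysis of the linearised problem [He], and is lifted only in a variable in which $\Lambda$ is constant.

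### New results

Our hypothesis on $g_0$ is:

**(H)** $f_1$ and $f_2$ are real-analytic, and each is either a Morse function or constant.

A *mirror* of $g_0$ is a reflection $x\mapsto c-x$ preserving a nonconstant $f_1$, or a reflection $y\mapsto c-y$ preserving a nonconstant $f_2$. Morse pairs without mirrors form an open and dense set of analytic pairs.

**Theorem A.** *Let $g_0$ satisfy (H), and let $g_\epsilon$ be an isospectral deformation of $g_0$. If $g_0$ has mirrors, assume they are isometries of every $g_\epsilon$.*

1. *If $g_\epsilon$ is a smooth family of smooth metrics, there is a smooth family of diffeomorphisms $\Phi_\epsilon$ such that $\Phi_\epsilon^*g_\epsilon-g_0$ vanishes to infinite order at $\epsilon=0$.*
2. *If moreover $\epsilon\mapsto g_\epsilon$ is real-analytic with values in $C^0$, then $\Phi_\epsilon^*g_\epsilon=g_0$ for small $\epsilon$.*
3. *If $g_\epsilon=(\Lambda+\sum_{n\ge1}\epsilon^nU_n)(dx^2+dy^2)$ with $U_n\in C^\infty(\mathbb T)$ and $\sup|U_n|\le C^n$, then $g_\epsilon$ is a translate of $g_0$ for small $\epsilon$.*

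Compared with [HKLV, Theorem 1.2], the conclusion is isometry instead of rearrangement. The trigonometric-polynomial assumption, the fixed conformal class and the condition on lengths are all removed.

One ingredient solves the linearised problem of [He] for all analytic perturbations. A *rotational rational torus* is an invariant torus of closed geodesics in a homology class $(m_1,m_2)$ with $m_1m_2\ne0$.

**Theorem B.** *Let $g_0$ satisfy (H) and let $U$ be real-analytic. Suppose that on each rotational rational torus, $\int_\gamma (U/\Lambda)\,ds$ is independent of the closed geodesic $\gamma$. Then $U=U_1(x)+U_2(y)$.*

Next, [HKLV, Theorem 1.1] holds for every metric on every closed surface, and in every degree.

**Theorem C.** *Let $(\Sigma,g)$ be a closed connected smooth surface and $U_1,\dots,U_d\in C^\infty(\Sigma)$. If $(1+\epsilon U_1+\dots+\epsilon^dU_d)g$ is isospectral for small $\epsilon$, then all $U_j$ vanish.*

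Finally, smooth Liouville tori are not always determined by their spectrum.

**Theorem D.** *Every $C^\infty$ neighbourhood of the flat metric on $\mathbb T$ contains two isospectral, non-isometric Liouville metrics.*

We do not prove the local uniqueness conjecture [HKLV, Conjecture 1.3]. Theorem A also does not cover deformations that break a mirror.

**Method and credit.** Instead of the wave trace, we use a second-variation identity whose terms are all nonnegative, so that nothing cancels. Testing a deformation on states concentrated on invariant tori follows Hezari and Zelditch [HZ]. The use of the second WKB term in §6 is in the spirit of [Z] and [CdV2]. In §5 we complexify the separation constant. This was suggested by the fibrewise holomorphic solutions of [PSU]; for a different continuation argument, for ellipses, see [Hu]. The estimate in Theorem C is of the kind used in [OPS], and Theorem D uses a classical trace identity (cf. [Ho]).

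## 2. The second variation

Sections 2–6 prove Theorems A and B. Let $P=-\Lambda^{-1}(\partial_x^2+\partial_y^2)$ on $L^2(\Lambda\,dx\,dy)$. Fix an orthonormal eigenbasis $\varphi_j$ with eigenvalues $\lambda_j$, and write $R_{jk}=\langle R\varphi_k,\varphi_j\rangle$ for an operator $R$.

### 2.1 Normal form

Let $\Psi_\epsilon=\mathrm{id}+\zeta_\epsilon$ have $g_\epsilon$-harmonic components, with $\zeta_\epsilon$ periodic and $\iint\zeta_\epsilon\,dx\,dy=0$. The metric $g_\epsilon$ is conformal to a flat metric, for which $\Psi_\epsilon$ is affine. So $\Psi_\epsilon$ is a diffeomorphism, and it depends smoothly on $\epsilon$. It carries $g_\epsilon$ to a metric with matrix $\Lambda_\epsilon A_\epsilon^{-1}$, where $A_\epsilon$ is constant, $\det A_\epsilon=1$ and $A_0=I$. By uniqueness, $\Psi_\epsilon$ commutes with the mirrors. In case 3 we take $\Psi_\epsilon=\mathrm{id}$. In all cases the eigenvalues are the min-max values of
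$$\iint A_\epsilon\nabla v\cdot\nabla\bar v\ \Big/\iint\Lambda_\epsilon|v|^2 .$$

In case 2, the matrix $\sqrt{\det g_\epsilon}\,g_\epsilon^{-1}=I+O(\epsilon)$ is analytic in $\epsilon$ with values in $C^0$. The flat Laplacian is an isomorphism $W^{1,4}\to W^{-1,4}$ on mean-zero functions. A Neumann series then shows that $\zeta_\epsilon$ is analytic in $\epsilon$ with values in $W^{1,4}\subset C^0$. The entries of $A_\epsilon$ are $(\ell_1\ell_2)^{-1}\int\langle d\Psi^i_\epsilon,d\Psi_\epsilon^j\rangle_{g_\epsilon}\,d\mathrm{vol}_{g_\epsilon}$. The Fourier coefficients of $\Lambda_\epsilon$ are $\int\chi\circ\Psi_\epsilon\,d\mathrm{vol}_{g_\epsilon}$, for characters $\chi$. Hence both are analytic in $\epsilon$. This is also clear in case 3.

We now fix the translations. If $f_1$ is nonconstant, choose a multiple $\chi_1(x)$ of a nontrivial character with $\int f_1\chi_1>0$. Translate in $x$ so that $\iint\Lambda_\epsilon\chi_1$ stays real. If $f_1$ has a mirror, this holds automatically and no translation is made. Do the same in $y$. These translations preserve the regularity and symmetry just described.

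Now $(A_\epsilon,\Lambda_\epsilon)$ has an asymptotic expansion in $\epsilon$, in the sup norm, with smooth coefficients. To prove Theorem A it suffices to show that all coefficients of positive order vanish. Suppose not, and let
$$\epsilon^\nu(B,U),\qquad \nu\ge1,$$
be the first nonzero term. Then $\operatorname{tr}B=0$, and $U$ is invariant under the mirrors. We will prove that
$$B=0,\qquad U=c_1f_1'+c_2f_2'\quad\text{for real constants }c_1,c_2. \tag{1}$$
For nonconstant $f_i$, the number $\int f_i'\chi_i$ is nonzero and purely imaginary, so the normalisation forces $c_i=0$. Thus (1) gives $(B,U)=0$, a contradiction.

### 2.2 A positive identity

Truncate $(A_\epsilon,\Lambda_\epsilon)$ after order $2\nu$. By min-max, each eigenvalue changes by $O(\epsilon^{2\nu+1})$. With $r_\epsilon=(\Lambda/\Lambda_\epsilon)^{1/2}$, the truncated problem is unitarily equivalent to
$$-r_\epsilon\Lambda^{-1}\operatorname{div}A_\epsilon\nabla\, r_\epsilon=P+\epsilon^\nu V+\dots+\epsilon^{2\nu}W+\cdots .$$
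This is an analytic family of self-adjoint second-order differential operators with smooth coefficients. Here
$$V=-\Lambda^{-1}\operatorname{div}B\nabla-\tfrac12(uP+Pu),\qquad u=U/\Lambda .$$

**Lemma 1.** *We have $V_{jk}=0$ whenever $\lambda_j=\lambda_k$. For every $E$,*
$$S(E):=\sum_{\lambda_j\le E<\lambda_k}\frac{|V_{jk}|^2}{\lambda_k-\lambda_j}=\sum_{\lambda_j\le E}W_{jj}. \tag{2}$$

*Proof.* We use analytic perturbation theory [K]. The $\epsilon^\nu$-coefficients of the eigenvalues issuing from $\lambda_j$ are the eigenvalues of the compression of $V$ to that eigenspace. They vanish, which gives the first claim.

Write the family as $P+R$, with $R=O(\epsilon^\nu)$. The sum of the eigenvalues issuing from those $\le E$ changes by
$$\sum_{\lambda_j\le E}R_{jj}-\sum_{\lambda_j\le E<\lambda_k}\frac{|R_{jk}|^2}{\lambda_k-\lambda_j}+O(\epsilon^{3\nu}).$$
The coefficient of $\epsilon^{2\nu}$ vanishes, which is (2). ∎

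We use the local Weyl law: for a classical pseudodifferential operator $R$ of order $2m\geq 0$ with principal symbol $\sigma(R)$,
$$\sum_{\lambda_j\le E}R_{jj}=(2\pi)^{-2}E^{m+1}\Big(\int_{|\xi|_{g_0}\le1}\sigma(R)+o(1)\Big).$$
In particular $S(E)=O(E^2)$.

A *quasimode* is a sequence of smooth unit vectors $\psi$ and numbers $\lambda\to\infty$ with $\|(P-\lambda)\psi\|=O(\lambda^{-\infty})$.

**Lemma 2.** *Let $(\psi,\lambda)$ and $(\psi',\lambda')$ be quasimodes with $\lambda'-\lambda=O(1)$.*

(a) $\langle V\psi,\psi\rangle=O(\lambda^{-\infty})$.

(b) *If $\sigma(V)$ is orthogonal in $L^2(S^*\mathbb T)$ to all functions invariant under the geodesic flow, then $\langle V\psi,\psi'\rangle=o(\lambda)$.*

*Proof.* Fix $K\ge4$. Replace $\psi,\psi'$ by their spectral projections to the windows of radius $\lambda^{-K}$ about $\lambda,\lambda'$. This changes matrix elements of second-order operators by $O(\lambda^{-\infty})$.

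Suppose $|\lambda-\lambda'|\le3\lambda^{-K}$. By Lemma 1, each of the $O(\lambda^2)$ relevant entries satisfies $|V_{jk}|^2\le C\lambda^{2-K}$. Hence $|\langle V\psi,\psi'\rangle|^2\le C\lambda^{4-K}$. This proves (a). It also reduces (b) to the case where $E=(\lambda+\lambda')/2$ separates the two windows.

Let $Z$ be a skew-adjoint classical pseudodifferential operator of order one. Define the second-order operators
$$V'=V+[Z,P],\qquad W'=W+[Z,V]+\tfrac12[Z,[Z,P]].$$
Then $V'_{jk}=V_{jk}+(\lambda_k-\lambda_j)Z_{jk}$. Passing from $(V,W)$ to $(V',W')$ adds
$$\sum_{\lambda_j\le E<\lambda_k}\Big(2\operatorname{Re}(Z_{jk}\overline{V_{jk}})+(\lambda_k-\lambda_j)|Z_{jk}|^2\Big)$$
to both sides of (2). So (2) holds for $(V',W')$. Call its left side $\tilde S(E)$. By the local Weyl law for $W'$, the ratio $\tilde S(E)/E^2$ has a limit. On the other hand,
$$\int_0^E\tilde S(t)\,dt\le\sum_{\lambda_j\le E}\|V'\varphi_j\|^2 .$$
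The local Weyl law for $(V')^2$ therefore bounds that limit by $C\|\sigma(V')\|^2_{L^2(S^*\mathbb T)}$, with $C$ independent of $Z$.

The windows lie on opposite sides of $E$ at bounded distance, so Cauchy–Schwarz gives $|\langle V'\psi,\psi'\rangle|^2\le C\tilde S(E)$. Also
$$\langle[Z,P]\psi,\psi'\rangle=(\lambda-\lambda')\langle Z\psi,\psi'\rangle+O(\lambda^{-\infty})=O(\lambda^{1/2}).$$
Therefore
$$\limsup\lambda^{-1}|\langle V\psi,\psi'\rangle|\le C\|\sigma(V')\|_{L^2(S^*\mathbb T)}.$$
By the choice of $Z$, the difference $\sigma(V')-\sigma(V)$ can be the derivative along the flow of any real smooth function on $S^*\mathbb T$. Such derivatives are dense in the orthogonal complement of the invariant functions. So the right side can be made arbitrarily small. ∎

## 3. Testing on invariant tori

On $S^*\mathbb T=\{\xi_1^2+\xi_2^2=\Lambda\}$, the function
$$e=\xi_1^2-f_1(x)=f_2(y)-\xi_2^2$$
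is a first integral. Its regular level components are tori $\gamma_1\times\gamma_2$. Each closed curve $\gamma_i$ is either a *graph* over the circle or an *oval* over an interval. At least one of the two is a graph, since $\Lambda>0$.

Put $dt_1=dx/\xi_1$ and $dt_2=dy/\xi_2$. Let $T_i=\oint dt_i>0$, and write $\langle\cdot\rangle_{\gamma_i}$ for the average with respect to $dt_i/T_i$. The geodesic vector field is $\Lambda^{-1}(\partial_{t_1}+\partial_{t_2})$, with invariant measure $\Lambda\,dt_1dt_2$.

Both curves are graphs exactly when $e\in J:=(-\min f_1,\min f_2)$. On a graph, $\xi_i=\pm p_i$, where
$$p_1=\sqrt{f_1+e},\qquad p_2=\sqrt{f_2-e}.$$
The angle variables are
$$\theta_1=\frac{2\pi}{T_1}\int_0^x\frac{ds}{p_1},\qquad \theta_2=\frac{2\pi}{T_2}\int_0^y\frac{ds}{p_2}.$$

On $J$ we have $(T_1/T_2)'<0$. If $\gamma_1$ is an oval, increase $e$ until the oval meets a critical point. Then $T_1\to\infty$ while $T_2$ stays bounded. Ovals $\gamma_2$ are treated symmetrically. So the analytic function $T_1/T_2$ is nonconstant on every family of tori, and **the flow is ergodic on almost every torus.**

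### WKB quasimodes

We use the standard one-dimensional WKB construction (see [CdV1] for ovals). Let $\gamma_1(e)$ be a family of regular curves, with $e$ in a compact interval, and put $I_1=\frac1{2\pi}\oint\xi_1\,dx>0$. There is a smooth function $\mathcal I_1(e,h)=I_1(e)+O(h^2)$ with the following property. Suppose $\mathcal I_1(e,h)=hn_1$, where $n_1\in\mathbb Z$ for a graph and $n_1\in\mathbb Z+\frac12$ for an oval. Then there is a unit vector $\psi_1\in L^2(dx)$ with
$$(h^2\partial_x^2+f_1+e)\psi_1=O(h^\infty)\quad\text{in }C^\infty .$$
It is microlocalised on $\gamma_1$, with semiclassical measure $dt_1/T_1$. For a graph,
$$\psi_1=c\,\tilde p^{-1/2}\exp\Big(\pm\frac ih\int_0^x\tilde p\Big),$$
where $\tilde p=p_1+O(h^2)$ is real and periodic, and $2\pi\mathcal I_1=\int_0^{\ell_1}\tilde p$. The same holds in $y$, with $f_2-e$ in place of $f_1+e$.

Since $I_1'=T_1/4\pi>0$ and $I_2'=-T_2/4\pi<0$, the curve $I=(I_1,I_2)$ is transverse to the rays from the origin. Let $H$ be homogeneous of degree two with $H(I(e))=1$. For large $n=(n_1,n_2)$ in the cone over this curve, the implicit function theorem solves $\mathcal I(e,h)=hn$. The solution satisfies $h^{-2}=H(n)+O(1)$, and $e$ is a smooth function of $n/|n|$ up to $O(h^2)$. The normalised product $\psi_1\psi_2$ is a quasimode of $P$ with $\lambda=h^{-2}$. Every regular torus is the limit of such a sequence.

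On $S^*\mathbb T$ we have $\Lambda\sigma(V)=B\xi\cdot\xi-U$. So Lemma 2(a) gives, on every regular torus,
$$\iint_{\gamma_1\times\gamma_2}(B\xi\cdot\xi-U)\,dt_1dt_2=0 . \tag{3}$$
Since almost every torus is ergodic, the hypothesis of Lemma 2(b) holds.

**Lemma 3.** *We have $B=0$. For nonzero integers $k_1,k_2$ and $e\in J$,*
$$\frac{|k_1|}{T_1(e)}=\frac{|k_2|}{T_2(e)}\quad\Longrightarrow\quad\iint U\exp\big(-ik_1\theta_1-ik_2\theta_2\big)\frac{dx\,dy}{p_1p_2}=0. \tag{R}$$
*If $f_2$ is constant, then also*
$$\iint U\Lambda^{-1/2}\exp(-2\pi iky/\ell_2)\,dx\,dy=0\qquad(k\ne0), \tag{4}$$
*and symmetrically if $f_1$ is constant.*

*Proof.* Comparing (3) for $\xi=(p_1,p_2)$ and $\xi=(p_1,-p_2)$ gives $B_{12}=0$ and
$$\iint\frac{B_{11}(f_1-f_2+2e)-U}{p_1p_2}\,dx\,dy=0\qquad(e\in J).$$
This identity continues to $\operatorname{Im}e>0$. Letting $e\to i\infty$ gives $B_{11}=0$, so $B=0$. Hence, for quasimodes,
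$$\langle V\psi,\psi'\rangle=-\tfrac12(\lambda+\lambda')\iint U\psi\overline{\psi'}\,dx\,dy+O(\lambda^{-\infty}). \tag{5}$$

Suppose $k_1/T_1+k_2/T_2=0$ at $e_*\in J$. This says that $k\cdot\nabla H(I(e_*))=0$. Let $n\to\infty$ in $\mathbb Z^2$ at bounded distance from the ray through $I(e_*)$. Take the quasimodes $\psi,\psi'$ with indices $n$ and $n+k$, using the plus signs. Then $\lambda'-\lambda=O(1)$, and both $1/h'-1/h$ and $e'-e$ are $O(h)$. The phases of $\psi_1'$ and $\psi_1$ therefore differ by
$$\frac{e'-e}{2h}\int_0^x\frac{ds}{p_1}+O(h).$$
At $x=\ell_1$ the difference equals $2\pi k_1$, so it converges uniformly to $k_1\theta_1$. The same holds in $y$. Now (5) and Lemma 2(b) give (R) for $k$. Conjugating $\psi_2$ and $\psi_2'$ gives it for $(k_1,-k_2)$.

If $f_2$ is constant, take $\psi_2$ proportional to $\exp(2\pi iky/\ell_2)$ and $e=f_2-(2\pi kh/\ell_2)^2$. Solving $\mathcal I_1(e,h)=hn_1$ gives $\lambda=n_1^2/I_1(f_2)^2+O(1)$. Lemma 2(b) for the indices $(n_1,0)$ and $(n_1,k)$ gives (4). ∎

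## 4. The perturbation is analytic

**Proposition 4.** *The function $u=U/\Lambda$ is real-analytic.*

### 4.1 A bound on heat coefficients

The heat kernel of $P$ has the expansion
$$K_t(z,z')\sim(4\pi t)^{-1}\exp\big(-d(z,z')^2/4t\big)\,a(t),\qquad a(t)=\sum_j t^ja_j(z,z'),$$
with $a_0=1$ on the diagonal [BGM]. Since $g_0$ is analytic, the $a_j$ are holomorphic on a fixed complex neighbourhood $\Omega$ of the diagonal, and $|a_j|\le C^{j+1}j!$ there. This is Hadamard's classical estimate. Indeed, in normal coordinates $v$ about $z$,
$$a_{j+1}(v)=-a_0(v)\int_0^1s^j\,(a_0^{-1}Pa_j)(sv)\,ds ,$$
and Cauchy's estimates give inductively $\sup_{|v|\le r}|a_j|\le C^{j+1}j!\,(r_0-r)^{-2j}$.

Since $B=0$, we have $V_{jk}=-\frac12(\lambda_j+\lambda_k)u_{jk}$. Put
$$D_{jk}(t)=\frac{e^{-t\lambda_j}-e^{-t\lambda_k}}{\lambda_k-\lambda_j},$$
extended by continuity when $\lambda_j=\lambda_k$, and
$$F(t)=\sum_{j,k}|u_{jk}|^2D_{jk}(t)=t\int_0^1\operatorname{Tr}\big(ue^{-stP}ue^{-(1-s)tP}\big)\,ds .$$
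Integrating (2) against $te^{-tE}dE$, and using the first part of Lemma 1, gives
$$\sum_{j,k}|V_{jk}|^2D_{jk}=2\operatorname{Tr}(We^{-tP}).$$
A direct computation shows that
$$\tfrac14(\lambda_j+\lambda_k)^2D_{jk}=D_{jk}''+\tfrac14\big[(3\lambda_j+\lambda_k)e^{-t\lambda_j}+(\lambda_j+3\lambda_k)e^{-t\lambda_k}\big].$$
Hence
$$F''(t)=\operatorname{Tr}\Big(\big(2W-\tfrac32u^2P-\tfrac12uPu\big)e^{-tP}\Big). \tag{6}$$
The operator in front of $e^{-tP}$ is a fixed second-order differential operator. The expansion of (6) therefore involves at most two derivatives of the $a_j$, and its coefficient of $t^n$ is at most $C^{n+1}n!$ in size.

We now expand $F$ directly. For $s\in[0,1]$ put $\tau=s(1-s)t$, and define $b_j(s)$ by the formal identity
$$a(st)\,a((1-s)t)\big/a(\tau)=\sum_jt^jb_j(s).$$
Then $b_0=a_0$. Bounds of the form $C^{j+1}j!$ are preserved by products and inverses of formal series. So, after shrinking $\Omega$, we have $|b_j(s)|\le C^{j+1}j!$ on $\Omega$, uniformly in $s$. Multiplying the two Gaussians gives
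$$4\pi t\,K_{st}K_{(1-s)t}\sim K_\tau\sum_jt^jb_j(s),$$
with the $b_j$ cut off near the diagonal. This expansion holds in $L^1(\mathbb T\times\mathbb T)$ uniformly in $s$, because heat kernels and their parametrices are bounded in $L^1$.

For a function $b$ defined near the diagonal, put
$$P^m[b]u(z)=P_{z'}^m\big(b(z,z')u(z')\big)\big|_{z'=z}.$$
Since $e^{-\tau P}\sim\sum(-\tau P)^m/m!$ on smooth functions, we obtain $4\pi F\sim\sum F_nt^n$ with
$$F_n=\sum_{j+m=n}\frac{(-1)^m}{m!}\int_0^1(s(1-s))^m\,\langle P^m[b_j(s)]u,u\rangle\,ds . \tag{7}$$
Integrating the expansion of (6) twice and comparing gives
$$|F_n|\le C^{n+1}n!. \tag{8}$$

### 4.2 The leading term dominates

For $n\ge1$ and $M\geq1$, set $N=Mn$ and $\|v\|_s=\|\max(\sqrt P,N)^sv\|$. Note that $\|v\|_{s-1}\le N^{-1}\|v\|_s$. Below, $C$ is independent of $n$ and of $M\ge M_0$, where $M_0$ is a large constant.

**Lemma 5.** *For $0\le m\le n$ and $b$ bounded and holomorphic on $\Omega$,*
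$$|\langle P^m[b]u,u\rangle|\le C\sup_\Omega|b|\;\|u\|_m^2 .$$
*If $b$ vanishes on the diagonal, $C$ can be replaced by $C/M$.*

*Proof. Step 1.* We claim that
$$\|\partial^\alpha v\|\le C^{|\alpha|+1}\|v\|_{|\alpha|}\qquad(|\alpha|\le n+1). \tag{9}$$
Let $|v|_s$ be the flat Sobolev norm with Fourier weight $\max(|k|,N)^s$. For $0\le s\le3n$, the weights at $k$ and $k'$ differ by a factor at most $\exp(3|k-k'|/M)$. The Fourier coefficients of $\Lambda$ decay exponentially, so multiplication by $\Lambda$ is uniformly bounded in these norms. Thus $|v|_{s+2}\le C|Pv|_s+N^2|v|_s$. Induction gives $|v|_s\le C^{s+1}\|v\|_s$ for even $s$, and interpolation gives it for odd $s$. This proves (9).

*Step 2.* Let $A$ be a differential operator of order $d\in\{0,1\}$ whose coefficients are holomorphic and bounded by $1$ on a fixed complex tube around $\mathbb T$. We claim that
$$\|Av\|_s\le C\|v\|_{s+d}\qquad(|s|\le2n). \tag{10}$$
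For $1\le j\le n$, the iterated commutator $\operatorname{ad}_P^jA$ has order at most $j+d$. Expand it into $2^j$ products and move all derivatives to the right. In a term ending in $\partial^\alpha$, at most $2j+d-|\alpha|$ derivatives have fallen on coefficients. Each costs a factor $Cj$ by Cauchy's estimate, if we shrink the tube each time by $1/(4j)$ of its original width. So the coefficient of $\partial^\alpha$ is at most $C^jj^{2j+d-|\alpha|}$. By (9) and $j\le N$,
$$\|(\operatorname{ad}_P^jA)v\|\le C^jj^j\|v\|_{j+d}.$$
The identity $P^nA=\sum_j\binom nj(\operatorname{ad}_P^jA)P^{n-j}$ now gives
$$\|Av\|_{2n}\le\|P^nAv\|+N^{2n}\|Av\|\le C\sum_{j\ge0}(Cn/N)^j\,\|v\|_{2n+d}.$$
This proves (10) for $s=2n$. The same bound for $A^*$, duality and interpolation give the full range.

*Step 3.* For $q\in\mathbb C^2$ let
$$P_q=e^{-q\cdot z}Pe^{q\cdot z}=P-2\Lambda^{-1}q\cdot\nabla-\Lambda^{-1}q\cdot q .$$
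By (10), $\|P_qv\|_s\le(1+C|q|/N)^2\|v\|_{s+2}$. Hence
$$\|P_q^mv\|_{-m}\le\exp(2C|q|/M)\,\|v\|_m .$$
We have $P^m[(z'-z)^\alpha]=\partial_q^\alpha P_q^m|_{q=0}$. Cauchy's estimate on the polydisc of radius $M|\alpha|$ gives
$$\|P^m[(z'-z)^\alpha]v\|_{-m}\le(C/M)^{|\alpha|}\|v\|_m .$$
Finally, write $b=\sum_\alpha b^\alpha(z)(z'-z)^\alpha$. The $b^\alpha$ are bounded by $C^{|\alpha|}\sup|b|$ on a fixed tube. Apply (10) to them and sum over $\alpha$. If $b$ vanishes on the diagonal, the term $\alpha=0$ is absent. ∎

*Proof of Proposition 4.* Let
$$\beta_m=\frac1{m!}\int_0^1(s(1-s))^m\,ds=\frac{m!}{(2m+1)!}.$$
Then $\beta_{n-j}\le(6n)^j\beta_n$. In (7), write $b_0=1+(b_0-1)$ and apply Lemma 5, using $j!\le n^j$. This gives
$$\langle P^nu,u\rangle\le\frac{|F_n|}{\beta_n}+\Big(\frac CM+C\sum_{j\ge1}\Big(\frac{6C}{M^2}\Big)^j\Big)\|u\|_n^2 .$$
Fix $M$ so that the bracket is at most $\frac12$. Since $\|u\|_n^2\le\langle P^nu,u\rangle+(Mn)^{2n}\|u\|^2$, the bound (8) yields $\|u\|_n\le C^{n}n^n$. By (9), $\|\partial^\alpha u\|\le C^nn^n$ whenever $|\alpha|=n$. So $u$ is analytic. ∎

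## 5. Proof of Theorem B

Along a geodesic, $ds=\Lambda\,dt_1=\Lambda\,dt_2$, and $\theta_1,\theta_2$ are linear in this time. Expanding $U$ in a Fourier series in $(\theta_1,\theta_2)$ shows that the hypothesis of Theorem B is equivalent to (R). So let $U$ be any analytic function satisfying (R).

Using principal square roots, extend $p_1,T_1,\theta_1$ to $e\in\mathbb C\setminus(-\infty,-\min f_1]$. Likewise extend $p_2,T_2,\theta_2$ to $e\in\mathbb C\setminus[\min f_2,\infty)$. For nonreal $e$, the functions $1/p_1$ and $1/p_2$ take values in the two different open quadrants of the right half-plane. Hence
$$|T_i|\ge2^{-1/2}\int|p_i|^{-1},\qquad T_1/T_2\notin\mathbb R . \tag{11}$$

### 5.1 An elliptic family

Let $X_\pm=p_1\partial_x\pm p_2\partial_y$. These vector fields commute, and
$$L_e:=X_+X_-=e(\partial_x^2+\partial_y^2)+f_1\partial_x^2+\tfrac12f_1'\partial_x-f_2\partial_y^2-\tfrac12f_2'\partial_y .$$
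For nonreal $e$ this operator is elliptic. Consider the problem
$$L_ew+c=U,\qquad w\in H^2,\quad\iint w=0,\quad c\in\mathbb C . \tag{12}$$
For large $|e|$, a Neumann series solves it uniquely, with $\|w\|_{H^2}=O(1/|e|)$.

Now let $e$ be nonreal and bounded, and put $\tau=p_2/p_1$. Since $\operatorname{Im}\tau^2=-\Lambda\operatorname{Im}e/|p_1|^4$, the function $\operatorname{Im}\tau$ has a fixed sign, and $|\operatorname{Im}\tau|\ge C^{-1}|\operatorname{Im}e|$. For any $v\in H^1$, substitute $v_x=p_1^{-1}X_\pm v\mp\tau v_y$ into the identity $\operatorname{Im}\iint v_x\overline{v_y}=0$. This yields
$$\|\nabla v\|\le C|\operatorname{Im}e|^{-K}\|X_\pm v\| \tag{13}$$
for some fixed $K$.

The range of $X_\pm$ has zero integral against $dx\,dy/(p_1p_2)$. By (11), any solution of (12) therefore has $|c|\le2\sup|U|$. If $U=0$, then $c=0$, and (13) shows that $X_-w$ is constant. That constant is zero by the same integration, so $w=0$.

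Thus (12) is an injective Fredholm problem for all nonreal $e$. Its index is zero, by continuity from large $|e|$. So it has a unique solution $w_e$, holomorphic in $e\in\mathbb C\setminus\mathbb R$. Put
$$m_e=\partial_x\partial_yw_e=\frac{X_+^2w_e-X_-^2w_e}{4p_1p_2}.$$
Applying (13) to $X_\mp w_e$ shows that $\|m_e\|_{L^2}$ grows at most like a power of $1/|\operatorname{Im}e|$. Hence the boundary values $m_{e\pm i0}$ exist as distributions on $\mathbb T\times\mathbb R$.

It suffices to show that these two boundary values agree. Then the pairing of $m_e$ with any smooth function is entire in $e$ and tends to zero at infinity, so $m_e=0$. Thus $w_e$ is a function of $x$ plus a function of $y$, and so is $U=L_ew_e+c$.

### 5.2 Reduction to one dimension

The half-lines $e<\min f_2$ and $e>-\min f_1$ cover $\mathbb R$. By symmetry we treat only the first. There, the test functions
$$\chi(e)\exp(2\pi ilx/\ell_1)\exp(-ik\theta_2(y,e)),\qquad k,l\in\mathbb Z,$$
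span a dense subspace. Those with $k=0$ annihilate $m_e$. For $k\ne0$ put
$$\kappa=\frac{2\pi|k|}{T_2},\qquad\phi=\int w_e\exp(-ik\theta_2)\frac{dy}{p_2},\qquad G=\int U\exp(-ik\theta_2)\frac{dy}{p_2}.$$
Then $\int m_e\exp(-ik\theta_2)\,dy=i\operatorname{sgn}(k)\,\kappa\,\partial_x\phi$. Writing $f,p,T,\ell$ for $f_1,p_1,T_1,\ell_1$, we have
$$(f+e)\phi''+\tfrac12f'\phi'+\kappa^2\phi=G. \tag{14}$$
Here $\kappa(e)$ and $G(x,e)$ are holomorphic near real $x$ and real $e<\min f_2$, and $\kappa>0$ for such $e$. By (11), $\kappa T$ is nonreal when $e$ is, so $\phi$ is then the unique periodic solution of (14).

It remains to show that each $x$-Fourier coefficient of $\phi$ continues holomorphically across $(-\infty,\min f_2)$.

If $f$ is constant, the $l$-th coefficient is $\hat G_l(e)/\big(\kappa^2-(f+e)(2\pi l/\ell)^2\big)$. On this half-line, the zeros of the denominator are simple and lie in $J$. The numerator vanishes at them by (R), which settles this case.

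### 5.3 Continuation for a Morse function

Call a real $e_0<\min f_2$ *good* if $\phi$ extends holomorphically to a complex neighbourhood of $(\mathbb R/\ell\mathbb Z)\times\{e_0\}$. Good points form an open set. We show that every point is good.

Where $p\ne0$, equation (14) says that the two functions $v=p\phi'\pm i\kappa\phi$ satisfy
$$pv'\mp i\kappa v=G .$$
With $t=\int_0^xds/p$, such a $v$ is periodic exactly when
$$\big(\exp(\mp i\kappa T)-1\big)\,v(0)=\int_0^\ell G\exp(\mp i\kappa t)\,\frac{dx}p .$$
On $J$, the factor on the left has only simple zeros, and (R) says that the right side vanishes at them. So every point of $J$ is good. Moreover,
$$\text{if }e\in J\text{ and }\kappa T\in2\pi\mathbb Z,\text{ then every solution of (14) is periodic.} \tag{15}$$

Suppose some point is not good, and let $e_0\le-\min f$ be the largest one. Write $\eta=e-e_0$. We extend $\phi$ across $e_0$ in three steps.

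*Step 1: the region $f+e_0\le0$.* Let $\mathcal K$ be a component of $\{f+e_0\le0\}$ that is not a point. The zeros of $f+e_0$ in $\mathcal K$ are simple zeros or nondegenerate maxima. Surround them by small disjoint complex discs $D_j$. For $e$ near $e_0$, equation (14) is regular along the connected set
$$\Gamma=\Big(\mathcal K\setminus\bigcup D_j\Big)\cup\bigcup\partial D_j .$$

Describe a solution by its Cauchy data $\mathbf c\in\mathbb C^2$ at a real point of $\Gamma$. The solution is holomorphic near $\mathcal K\cup\bigcup \overline{D_j}$ exactly when it is single-valued along $\Gamma$ and has no negative Laurent coefficients on any $\partial D_j$. These conditions are affine equations for $\mathbf c$, with coefficients holomorphic in a disc $|\eta|<\delta$.

For small real $\eta>0$, all zeros of $f+e$ in the $D_j$ are real. Since $e$ is good, $\phi$ is analytic at them. So the Cauchy data $\mathbf c(e)$ of $\phi$ satisfy the equations for such $\eta$. By the identity theorem they do so on the whole slit disc $\{|\eta|<\delta\}\setminus(-\delta,0]$.

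At $\eta=0$, the homogeneous equations have only the zero solution. Indeed, let $\phi_0$ be a holomorphic solution near $\mathcal K$ with $G=0$. On a component of $\{f+e_0<0\}$ in $\mathcal K$, put $q=\sqrt{-f-e_0}$. Then
$$(q\,\phi_0'\,\overline{\phi_0})'=q|\phi_0'|^2+\kappa^2|\phi_0|^2/q .$$
The left side integrates to zero, because either $q$ vanishes at the endpoints or the component is the whole circle. Hence $\phi_0=0$.

So two of the affine equations have an invertible matrix near $\eta=0$. By Cramer's rule, $\mathbf c(e)$ extends holomorphically to $e_0$. By Cauchy's formula in the discs, $\phi$ extends to a neighbourhood of $\mathcal K\times\{e_0\}$.

*Step 2: a local solution at a minimum.* Let $x_*$ be a local minimum of $f$ with $f(x_*)+e_0=0$. Take a real-analytic coordinate $z$ with $f+e_0=z^2$ and $\mu=dz/dx>0$. After division by $\mu^2$, the operator in (14) becomes $\mathcal L+\mathcal E$, where $\omega=\kappa(e_0)/\mu(0)>0$ and
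$$\mathcal L=(z\partial_z)^2+\omega^2,\qquad\mathcal E=\eta\,\partial_z^2+(z^2+\eta)\frac{\mu_z}{\mu}\partial_z+\Big(\frac{\kappa^2}{\mu^2}-\omega^2\Big).$$
We have $\mathcal Lz^n=(n^2+\omega^2)z^n$. On power series with the norm $\sum|c_n|r^n$, it follows that $\|\mathcal E\mathcal L^{-1}\|\le C(r+|\eta|r^{-2})$. Choose $r$ small, and then $\eta$ small. A Neumann series gives a solution of (14) that is holomorphic near $(x_*,e_0)$.

*Step 3: the local solutions agree.* Remove from the circle the sets $\mathcal K$ of Step 1. If $e_0<-\min f$, a finite union of arcs remains, and we treat each arc separately. If $e_0=-\min f$, the whole circle remains.

Let $x_1<\dots<x_r$ be the zeros of $f+e_0$ on the arc or circle. They are all minima. Let $\phi_1,\dots,\phi_r$ be the local solutions from Step 2.

* For an arc, let $x_0,x_{r+1}$ be its endpoints. Let $\phi_0,\phi_{r+1}$ be the extensions of $\phi$ near them given by Step 1. Put $j_0=0$.
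* For the circle, work on $\mathbb R$. Put $x_{r+1}=x_1+\ell$, $\phi_{r+1}(x)=\phi_1(x-\ell)$ and $j_0=1$.

For $j_0\le j\le r$ choose $y_j\in(x_j,x_{j+1})$. The equation is regular on this interval, so $\phi_j$ and $\phi_{j+1}$ extend holomorphically to $(y_j,e_0)$. Fix a sign, let $v_j=p\phi_j'\pm i\kappa\phi_j$, and set
$$C_j(\eta)=(v_{j+1}-v_j)(y_j).$$
Each $C_j$ is holomorphic at $\eta=0$. For small real $\eta>0$ we have $p>0$ along the whole arc or circle, so all the $v_j$ extend along it. Telescoping gives
$$(v_{r+1}-v_{j_0})(y_r)=\sum_{j=j_0}^rC_j(\eta)\exp\Big(\pm i\kappa\int_{y_j}^{y_r}\frac{dx}p\Big). \tag{16}$$
Let $\omega_i>0$ be the number $\omega$ of Step 2 at $x_i$, and put $\sigma_j=\omega_{j+1}+\dots+\omega_r$. Then $\sigma_0>\dots>\sigma_r=0$. As $\eta\downarrow0$,
$$\kappa\int_{y_j}^{y_r}\frac{dx}p=\sigma_j\log\frac1\eta+\text{const}+o(1).$$

Suppose some $C_j$ is not identically zero. Divide (16) by the lowest power of $\eta$ occurring in the $C_j$. The right side becomes
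$$\sum_{j=j_0}^r c_j\exp\Big(\pm i\sigma_j\log\frac1\eta\Big)+o(1),\qquad(c_j)\ne0. \tag{17}$$

For an arc, the left side of (16) vanishes for all small $\eta>0$, because both solutions equal $\phi$. But a nontrivial exponential sum with distinct real frequencies does not tend to zero. This is a contradiction.

For the circle, (15) shows that the left side vanishes whenever $\kappa T=2\pi n$. Since $\kappa T=\sigma_0\log(1/\eta)+\text{const}+o(1)$, this occurs for all large integers $n$. Then (17) gives
$$\sum_{j=1}^rc_j'\exp(\pm2\pi in\sigma_j/\sigma_0)\to0,\qquad|c_j'|=|c_j| .$$
The numbers $\sigma_j/\sigma_0$ are distinct elements of $[0,1)$, so this too is impossible.

Hence all $C_j$ vanish, for both signs, and the $\phi_j$ glue. For an arc they extend $\phi$ along it. For the circle they form a periodic solution, which equals $\phi$ by uniqueness for nonreal $e$. So $e_0$ is good, a contradiction. This proves Theorem B. ∎

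## 6. End of the proof of Theorem A

By Lemma 3, Proposition 4 and Theorem B, we have $B=0$ and $U=U_1(x)+U_2(y)$ with $U_1,U_2$ analytic. It remains to prove that $U_i=c_if_i'$.

**Leading order.** By (3),
$$\langle U_1\rangle_{\gamma_1}+\langle U_2\rangle_{\gamma_2}=0$$
on every regular torus. For graphs, the two averages extend holomorphically to the two slit planes of §5, and they are bounded by (11). The slit planes cover $\mathbb C$ and have connected intersection. So $\langle U_1\rangle$ and $-\langle U_2\rangle$ glue to a bounded entire function, which is constant.

After moving a constant from $U_1$ to $U_2$, both averages vanish on all graphs. Every oval is paired with a graph, so they vanish on all ovals too.

If $f_i$ is constant, (4) shows that $U_i$ is constant, hence zero. By symmetry it remains to treat a nonconstant $f_1$.

Write $f=f_1$ and $Q=f+e$. Near a maximum $x_0$ of $f$, take an analytic coordinate $z$ with $f=f(x_0)-z^2$. The small ovals correspond to $Q=\eta-z^2$ with $\eta>0$ small. Their averages vanish, so
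$$\int_{-\sqrt\eta}^{\sqrt\eta}U_1\,x_z\,(\eta-z^2)^{-1/2}dz=0 .$$
Taylor expansion shows that $U_1x_z$ is odd in $z$. Since $f'x_z=-2z$, near $x_0$ we have
$$U_1=f'\,Y,\qquad Y=\Upsilon(z^2),\quad\Upsilon\text{ analytic}.$$

**Second order.** The equation
$$\mathcal Ma:=4Qa'+2Q'a=U_1$$
has a solution $a_1(x,e)$ in each of the two cases we need:
$$a_1=\frac1{4p_1}\int_0^x\frac{U_1}{p_1}\quad\text{(graphs)},\qquad a_1=\frac14\int_0^1\Upsilon(\eta-sQ)\,\frac{ds}{\sqrt s}\quad\text{(small ovals)}.$$
The first is periodic because $\langle U_1\rangle=0$. The second is analytic near $x_0$, and we cut it off away from the oval's projection, where $\psi_1=O(h^\infty)$. Define $a_2$ for graphs $\gamma_2$ in the same way.

The equation for $\psi_1$ implies $(h^2\partial_x^3+\mathcal M)|\psi_1|^2=O(h^\infty)$. This operator is skew-adjoint, so
$$\int U_1|\psi_1|^2dx=-h^2\int a_1'''|\psi_1|^2dx+O(h^\infty).$$
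The same holds in $y$. Lemma 2(a) and (5) now give
$$\langle a_1'''\rangle_{\gamma_1}+\langle a_2'''\rangle_{\gamma_2}=0 .$$
For graphs, both terms are again holomorphic on the slit planes, and they are $O(1/|e|)$ at infinity. By the same gluing they vanish. Hence $\langle a_1'''\rangle_{\gamma_1}=0$ on the small ovals.

Write this last average as an integral over a complex contour enclosing both turning points. On this contour $Q^{1/2}$ is single-valued. Direct differentiation gives
$$(Q^{-1/2})'''=-\mathcal M\rho,\qquad\text{where }\ \rho=\tfrac18f''Q^{-5/2}-\tfrac5{32}f'^2Q^{-7/2},$$
and $f'\rho=\tfrac1{16}(f'^2Q^{-5/2})'$. Integrating by parts,
$$0=\oint a_1'''Q^{-1/2}dx=\oint a_1\,\mathcal M\rho\,dx=-\oint U_1\rho\,dx=\frac14\oint\frac{z^2\,Y_z\,x_z^{-2}}{(\eta-z^2)^{5/2}}\,dz .$$
On a fixed small circle, $(\eta-z^2)^{-5/2}=\sum_{j\ge0}d_j\eta^jz^{-5-2j}$ with all $d_j\ne0$. So the Taylor coefficients of $Y_zx_z^{-2}$ of orders $2,4,\dots$ vanish. The constant term vanishes because $Y_z$ is odd. Thus $Y_zx_z^{-2}$ and $Y_z$ are both odd, which leaves two cases.

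* If $Y_z\equiv0$, then $U_1=c_1f'$ near $x_0$, and hence everywhere by analyticity.
* Otherwise $x_z$ is even. Then $f$ is symmetric about $x_0$, so $g_0$ has a mirror there and $U_1$ is even about $x_0$. But $U_1=f'Y$ is odd about $x_0$. Hence $U_1=0$.

This proves (1), and with it Theorem A. ∎

## 7. Proofs of Theorems C and D

*Proof of Theorem C.* Let $\rho_\epsilon=1+\sum\epsilon^jU_j$, and let $\mathcal J$ be the largest interval about $0$ on which $\rho_\epsilon>0$. The area and the integral of the squared curvature are heat invariants [BGM]. For $\rho_\epsilon g$ they equal
$$\int\rho_\epsilon\,d\mathrm{vol}_g\qquad\text{and}\qquad\int\big(K_g-\tfrac12\Delta_g\log\rho_\epsilon\big)^2\rho_\epsilon^{-1}\,d\mathrm{vol}_g .$$
Both are analytic in $\epsilon\in\mathcal J$, hence constant on $\mathcal J$. In particular every $U_j$ has mean zero.

Suppose some $U_j$ is nonzero. The last nonzero one takes a negative value. So $\mathcal J$ has a finite right endpoint $\epsilon_*$, and $\min\rho_\epsilon\to0$ as $\epsilon\uparrow\epsilon_*$.

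On $[0,\epsilon_*)$ the functions $\rho_\epsilon$ are bounded above. The second invariant therefore bounds $\|\Delta_g\log\rho_\epsilon\|_{L^2}$. Since $H^2\subset C^0$ on a surface, the oscillation of $\log\rho_\epsilon$ is bounded. The area constraint gives $\max\rho_\epsilon\ge1$, so $\min\rho_\epsilon$ stays away from zero. This is a contradiction. ∎

*Proof of Theorem D.* Let $b\ge0$ be a smooth function on $\mathbb R/\ell_1\mathbb Z$ that is positive exactly on a short interval $(-\delta,\delta)$ and is not even. It can be taken arbitrarily small in $C^\infty$. Choose points $c_1,c_2,c_3$ that cut the circle into three arcs of distinct lengths, each greater than $2\delta$. Put
$$g^\pm=f^\pm(x)(dx^2+dy^2),\qquad f^\pm(x)=1+\sum_{j=1}^3b(x\mp c_j).$$
Both profiles consist of three identical bumps. The flat gaps between them, of lengths $d_1,d_2,d_3$, occur in opposite cyclic orders.

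Separating $y$ gives the periodic problems
$$-v''+(2\pi k/\ell_2)^2v=\lambda f^\pm v,\qquad k\in\mathbb Z .$$
The trace of the monodromy matrix, as a function of $\lambda$, determines their eigenvalues and multiplicities [E, Chapter 2]. Let $R$ be the transfer matrix across a bump, and $\exp(dN)$ the transfer matrix across a gap of length $d$. It suffices to show that
$$\operatorname{tr}\big(Re^{d_1N}Re^{d_2N}Re^{d_3N}\big)=\operatorname{tr}\big(Re^{d_3N}Re^{d_2N}Re^{d_1N}\big).$$
For symmetric $R$ and $N$ this follows by transposition. A generic pair of complex $2\times2$ matrices is simultaneously conjugate to a symmetric pair: diagonalise $N$, then conjugate by a diagonal matrix. By continuity the identity always holds. So $g^+$ and $g^-$ are isospectral.

An isometry between them would be a conformal automorphism of the flat torus, hence a Euclidean isometry. It would preserve the vertical direction, and so give $f^+(x)=f^-(\pm x+c)$. The plus sign is excluded by the cyclic order of the gaps. The minus sign is excluded because $b$ is not even. ∎
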